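# Global controllability of wave maps on the circle: a short proof, with the sharp time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Coron, Krieger and Xiang proved that a localized force can steer a wave map from the circle to a compact manifold between any two homotopic states, in a time depending on their energy. We give a short, self-contained proof. We take a homotopy, solve the free equation sideways from finitely many vertical lines, and join the results to the homotopy by an explicit fold inside the control region. One contraction argument then makes the control continuous in time. The proof also gives the sharp control time, which depends neither on the data nor on the target.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and let $\omega\subset\mathbb T$ be open and nonempty. Let $\mathcal N$ be a smooth compact Riemannian manifold without boundary, isometrically embedded in $\mathbb R^d$. Write $\Pi$ for its second fundamental form and $P(y)$ for the orthogonal projection onto $T_y\mathcal N$. The controlled wave maps equation is

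$$
\tau(\phi):=\phi_{tt}-\phi_{xx}-\Pi(\phi)(\phi_t,\phi_t)+\Pi(\phi)(\phi_x,\phi_x)=\mathbf 1_\omega P(\phi)f. \tag{1}
$$

This is the equation of [CKX2], with $f$ replaced by $-f$.

A *state* is a pair $(\alpha,\beta)\in H^1(\mathbb T;\mathcal N)\times L^2(\mathbb T;\mathbb R^d)$ with $\beta\in T_\alpha\mathcal N$ almost everywhere. Two states are *homotopic* if their first components are. A *solution* is an $\mathcal N$-valued map in $C([0,T];H^1)\cap C^1([0,T];L^2)$ satisfying (1) in distributions. A solution is itself a homotopy, so only homotopic states can be joined.

Let $L$ be the largest length of an arc disjoint from $\omega$, with $L=0$ if there is none.

**Theorem 1.** *Let $T>L$. For any two homotopic states there is a control $f\in C([0,T];L^2(\mathbb T))$, compactly supported in $(0,T)\times\omega$, such that (1) has a unique solution starting from the first state, and this solution reaches the second state at time $T$.*

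*If $0<T\le L$ and $\dim\mathcal N\ge1$, there are homotopic states that no $L^2$ control joins in time $T$.*

If $\mathbf 1_\omega$ is replaced by a nonzero continuous cutoff, apply the theorem to the set where the cutoff is nonzero and divide $f$ by the cutoff.

### Previous results

Krieger and Xiang [KX] treated sphere targets below the energy $2\pi$. Coron, Krieger and Xiang [CKX1] removed the energy restriction for spheres. They also found the threshold time $L$ for the target $\mathbb S^1$, where the equation reduces to a linear one.

The general result is [CKX2, Theorem 1.1]. For orientable $\mathcal N$ and each $M>0$, it gives a time $T(M)$ in which any two homotopic states of energy less than $M$ can be joined by a control in $C([0,T];L^2)$. To my knowledge, that paper contains the only previous proofs. They combine:

- quantitative propagation of smallness;
- convergence of the damped flow to closed geodesics;
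- local controllability near geodesics, through moving frames, an observability inequality and an iteration scheme;
- a controlled passage from one closed geodesic to another.

### What is new

Theorem 1 contains [CKX2, Theorem 1.1], and its proof uses none of these ingredients. Section 3 constructs an $L^2$ control from the classical Cauchy theory alone. Section 4 makes the control continuous in time. The Cauchy theory is reproved in Section 6, so nothing below depends on the cited papers.

The same argument removes orientability and gives the sharp time. This answers question (Q3) of [CKX1] for compact targets and question (iv) in the introduction of [CKX2]. The separate theorems of [CKX2] on the damped equation are neither used nor reproved.

### Credit for ideas

Constructing controls by exchanging $t$ and $x$ is a classical idea; see Cirinà [Ci], Littman [Lit] and, for small solutions of quasilinear wave equations, Li and Yu [LY]. The same symmetry is used for estimates in [Zu, KX, CKX2]. The observation that any sufficiently regular map solves the controlled equation inside $\omega$ is used in [CKX2, Section 6].

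The point here is that the sideways problem for wave maps is again the wave maps equation, so it is globally solvable for large data. What remains is to glue while staying in $\mathcal N$, which formula (3) does, and to repair the time regularity of the control.

## 2. Notation and the Cauchy problem

Functions on $\mathbb R\times\mathbb T$ are regarded as periodic functions on $\mathbb R^2$. We use the null coordinates $u=(t+x)/2$ and $v=(t-x)/2$, with the measure $du\,dv$. Then $\partial_u=\partial_t+\partial_x$ and $\partial_v=\partial_t-\partial_x$.

An $\mathbb R^d$-valued function $z$ is *of class $X$* on an open set if $z,z_u,z_v,z_{uv}$ are locally square integrable there. We write $z\in X$ if this holds on $\mathbb R^2$. For $D\subset\mathbb R^2$ put

$$
\|z\|_D=\|\mathbf 1_Dz\|_{L^\infty}+\|\mathbf 1_Dz_u\|_{L^2_uL^\infty_v}+\|\mathbf 1_Dz_v\|_{L^2_vL^\infty_u}.
$$

Fubini's theorem gives the standard null form estimate

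$$
\big\|\,|z_u|\,|w_v|\,\big\|_{L^2(D)}\le\|z\|_D\|w\|_D. \tag{2}
$$

We use two elementary properties of $X$.

**(X1)** Every $z\in X$ is continuous, and $\|z\|_D<\infty$ for bounded $D$. The maps $t\mapsto(z,z_t)(t,\cdot)$ and $x\mapsto(z,z_x)(\cdot,x)$ are continuous into $H^1_{\rm loc}\times L^2_{\rm loc}$.

**(X2)** $X$ is stable under multiplication by smooth functions and under $z\mapsto g\circ z$ for smooth $g$. The usual rules of differentiation hold.

To see this, let $R$ be a rectangle in the coordinates $(u,v)$. For smooth $z$, the one-variable embedding $H^1\subset L^\infty$ gives $\|z\|_R\le C_R\|(z,z_u,z_v,z_{uv})\|_{L^2(R)}$. In turn, $\|z\|_R$ controls the $L^2$ norms of $z_u$ and $z_v$ on every segment of $R$ where $t$ or $x$ is constant. Both properties now follow by mollification and (2).

Let $\sigma:U\to\mathcal N$ be the nearest point projection on a thin tube $U=\{y:\operatorname{dist}(y,\mathcal N)<r\}$, extended smoothly to $\mathbb R^d$. For $y\in\mathcal N$ we have $\sigma'(y)=P(y)$, and $\sigma''(y)=\Pi(y)$ on tangent vectors. Differentiating $\phi=\sigma(\phi)$ twice shows that, for $\mathcal N$-valued $\phi$ of class $X$,

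$$
\tau(\phi)=\phi_{uv}-\Pi(\phi)(\phi_u,\phi_v)=P(\phi)\phi_{uv}\in L^2_{\rm loc}.
$$

We call such a $\phi$ a *wave map* if $\tau(\phi)=0$. A *characteristic triangle* is a closed triangle with its base on a line $t=\text{const}$ and its other sides parallel to the $u$ and $v$ axes.

**Proposition 2 (Cauchy problem).**

*(a) Let $(\alpha,\beta)\in H^1_{\rm loc}(\mathbb R;\mathcal N)\times L^2_{\rm loc}(\mathbb R)$ with $\beta\in T_\alpha\mathcal N$ almost everywhere. There is a wave map on $\mathbb R^2$ with $(\phi,\phi_t)(0,\cdot)=(\alpha,\beta)$.*

*(b) Let $\Delta$ be a characteristic triangle and $f\in L^2(\Delta)$. Suppose that two elements of $X$ are $\mathcal N$-valued on $\Delta$, solve $\tau(\phi)=P(\phi)f$ there, and have the same Cauchy data on the base. Then they agree on $\Delta$.*

*(c) Every solution of (1) with $f\in L^2((0,T)\times\mathbb T)$ is the restriction of an element of $X$.*

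Results of this kind are classical [Gu, KT, Zh], and a proof is given in Section 6. By (b), periodic data give periodic wave maps. By (b) and (c), solutions of (1) are unique.

Exchanging $t$ and $x$ preserves $X$ and only changes the sign of $\tau$. Hence **(a) and (b) also hold sideways**, with data $(\phi,\phi_x)$ on a line $x=\text{const}$.

## 3. Construction of the trajectory

Let $T>L$. Translate the time interval to $[-T/2,T/2]$ and put $\Omega=(-T/2,T/2)\times\omega$. We may assume $\omega\ne\mathbb T$, since deleting a point from $\mathbb T$ leaves $L=0$.

Let $\phi^-$ be the wave map on $\mathbb R\times\mathbb T$ that takes the initial state at $t=-T/2$. Let $\phi^+$ be the one that takes the final state at $t=T/2$. We seek $\Phi:\mathbb R\times\mathbb T\to\mathcal N$ of class $X$ such that

$$
\Phi=\phi^\pm\ \text{ near }t=\pm T/2,\qquad \tau(\Phi)\ \text{ has compact support in }\Omega. \tag{$*$}
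$$

Since $\tau(\Phi)$ is tangent to $\mathcal N$, such a map solves (1) with the $L^2$ control $f=\tau(\Phi)$, and it joins the two states.

The following lemma lets us work with maps that are merely continuous on a compact set.

**Lemma 3.** *Let $G:\mathbb R\times\mathbb T\to\mathcal N$ be continuous, and of class $X$ outside a compact set $S$. For every open $O\supset S$ there is a map $\mathbb R\times\mathbb T\to\mathcal N$ of class $X$ that equals $G$ outside a compact subset of $O$.*

*Proof.* Choose $\theta\in C_c^\infty(O;[0,1])$ equal to $1$ near $S$. Choose a smooth $\mathbb R^d$-valued $\tilde G$ with $|\tilde G-G|<r$ on $\operatorname{supp}\theta$. Take $\sigma\big((1-\theta)G+\theta\tilde G\big)$. ∎

Every interval of length greater than $L$ meets $\omega$, so there are points

$$
x_0<x_1<\dots<x_m=x_0+2\pi
$$

in $\omega$ with all gaps less than $T$. Indeed, as long as $x_j+T\le x_0+2\pi$, choose $x_{j+1}\in\omega\cap(x_j+\frac{T-L}2,\,x_j+T)$. (If $T>2\pi$, then $m=1$ suffices.) Fix $\delta>0$ with $x_{j+1}-x_j+2\delta<T$ for all $j$.

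**Step 1: a homotopy.** The loops $\phi^-(-\delta/2,\cdot)$ and $\phi^+(\delta/2,\cdot)$ are homotopic, because the given states are. Use $\phi^-$ for $t\le-\delta/2$, use $\phi^+$ for $t\ge\delta/2$, and use a homotopy in between. Lemma 3 then gives $H:\mathbb R\times\mathbb T\to\mathcal N$ of class $X$ with

$$
H=\phi^-\ \text{ for }t\le-\delta,\qquad H=\phi^+\ \text{ for }t\ge\delta .
$$

We now modify $H$ in each strip $x_j\le x\le x_{j+1}$, leaving it unchanged near the edges. Translate the strip to $|x|\le\ell$. Then $\pm\ell\in\omega$ and $\delta+\ell<T/2$.

**Step 2: solve sideways.** Let $\psi$ be the wave map on $\mathbb R^2$ with $(\psi,\psi_x)=(H,H_x)$ on the line $x=0$. It has the same data as $\phi^+$ on the half-line $t\ge\delta$, and the same data as $\phi^-$ on the half-line $t\le-\delta$. By sideways uniqueness,

$$
\psi(t,x)=H(t,x)\qquad\text{whenever } x=0\ \text{ or }\ |t|\ge\delta+|x|.
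$$

**Step 3: fold.** Choose $0<b<\ell$ with $\{b\le|x|\le\ell\}\subset\omega$. The two segments $\{|x|=b,\ |t|\le\delta+b\}$ lie in the open set $\Omega\cap\{|x|<\ell\}$. Let $\rho(t,x)\in[0,1]$ be continuous, compactly supported in this open set, and equal to $1$ on the two segments. Define

$$
G(t,x)=\begin{cases}\psi\big(t,(1-\rho(t,x))\,x\big),&|x|\le b,\\[2pt] H\big(t,(1-\rho(t,x))\,x\big),&b\le|x|\le\ell.\end{cases} \tag{3}
$$

The idea is to pass from $\psi$ to $H$ by running back along $\psi$ to the midline, where the two maps agree, and then out again along $H$.

The two formulas agree on $|x|=b$:

- If $|t|\le\delta+b$, then $\rho=1$, and both give $H(t,0)$.
- If $|t|>\delta+b$, they agree by Step 2, since $|(1-\rho)x|\le b$.

Thus $G$ is continuous and $\mathcal N$-valued. Consider the compact set

$$
S=\operatorname{supp}\rho\ \cup\ \{|t|\le\delta,\ b\le|x|\le\ell\}\ \subset\ \Omega .
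$$

Near a point outside $S$ with $|x|<b$, we have $G=\psi$. At a point outside $S$ with $|x|\ge b$, we have $|t|>\delta$, and $G=H$ nearby. (If $|x|=b$, then $|t|>\delta+b$, so $\psi=H$ nearby.) Hence $G$ is a wave map outside $S$. Moreover $G=H$ near $|x|=\ell$, and $G=H$ near $t=\pm T/2$ because $\delta+\ell<T/2$.

The maps $G$ from the different strips therefore form one continuous map $\mathbb R\times\mathbb T\to\mathcal N$. It is a wave map outside a compact subset of $\Omega$, and it equals $\phi^\pm$ near $t=\pm T/2$. Lemma 3 with $O=\Omega$ gives a map $\Phi$ satisfying $(*)$.

This proves controllability with a control in $L^2_{t,x}$.

## 4. Making the control continuous in time

The control $\tau(\Phi)$ may contain products of a $u$-derivative and a $v$-derivative, and these need not lie in $C_tL^2_x$. We remove them by a small perturbation of $\Phi$ inside $\Omega$. The two tools we need do not use Proposition 2, and they will also prove it.

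### Removing the constraint

**Lemma 4.** *After decreasing $r$, there is a smooth compactly supported field $\Gamma$ of bilinear maps $\mathbb R^d\times\mathbb R^d\to\mathbb R^d$ such that the operator*

$$
\mathcal T(\Psi)=\Psi_{uv}+\Gamma(\Psi)(\Psi_u,\Psi_v)
$$

*has the following properties on maps of class $X$. If $\Psi$ takes values in $\mathcal N$, then $\mathcal T(\Psi)=\tau(\Psi)$. If $\Psi$ takes values in $U$, then*

$$
\tau(\sigma\circ\Psi)=\sigma'(\Psi)\,\mathcal T(\Psi).
$$

*Proof.* Put $M(y)=\sigma'(y)+P(\sigma(y))-I$. On $\mathcal N$ this is the reflection $2P-I$, so $M$ is invertible near $\overline U$ if $r$ is small. Set $\Gamma=M^{-1}\sigma''$ on $U$ and extend it smoothly with compact support.

On $\mathcal N$ and for tangent vectors, $\Gamma=(2P-I)\Pi=-\Pi$. This is the first claim.

The range of $\sigma'(y)$ is tangent at $\sigma(y)$, so $P(\sigma)M=\sigma'$. Therefore $\sigma'\Gamma=P(\sigma)\sigma''$, and

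$$
\tau(\sigma\circ\Psi)=P(\sigma(\Psi))\big[\sigma'(\Psi)\Psi_{uv}+\sigma''(\Psi)(\Psi_u,\Psi_v)\big]=\sigma'(\Psi)\,\mathcal T(\Psi).\qquad∎
$$

### A contraction argument

Call an expression $F(z)$ *admissible on $D$* if it is the sum of a fixed function in $L^2(D)$ and finitely many terms $B(t,x,z)(\xi_u,\eta_v)$, where:

- each of $\xi,\eta$ is either $z$ or a fixed element of $X$ with finite norm $\|\cdot\|_D$;
- the bilinear map $B(t,x,y)$ is continuous, and is uniformly bounded and uniformly Lipschitz in $y$ on $D\times\{|y|\le1\}$.

By (2), there is then a constant $A>0$, depending only on these bounds, such that

$$
\|F(z)\|_{L^2(D)}\le A,\qquad\|F(z)-F(\tilde z)\|_{L^2(D)}\le A\|z-\tilde z\|_D
$$

whenever $\|z\|_D,\|\tilde z\|_D\le1$.

**Lemma 5.** *Let $K:L^2(D)\to X$ be linear, with $\|Kg\|_D\le\varepsilon\|g\|_{L^2(D)}$ and $\varepsilon A<1$. Then $z=KF(z)$ has a solution with $\|z\|_D\le\varepsilon A$.*

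*Proof.* The map $g\mapsto F(Kg)$ is a contraction of the closed ball of radius $A$ in $L^2(D)$. Take $z=Kg$, where $g$ is its fixed point. ∎

We apply this to the following operators, extending $g$ by zero outside $D$:

$$
K_\lambda g(u,v)=\int_{-\infty}^u\int_{-\infty}^ve^{-\lambda(u-u')-\lambda(v-v')}g(u',v')\,dv'\,du'.
$$

They satisfy $(\partial_u+\lambda)(\partial_v+\lambda)K_\lambda g=g$. For $\lambda\ge1$ we have $K_\lambda g\in X$ and

$$
\|K_\lambda g\|_{\mathbb R^2}\le4\lambda^{-1/2}\|g\|_{L^2}. \tag{4}
$$

Indeed, $K_\lambda=J_uJ_v$, where $J$ is convolution in one variable with $e^{-\lambda s}\mathbf 1_{s>0}$. The Cauchy–Schwarz and Young inequalities give

$$
\|Jh\|_\infty\le(2\lambda)^{-1/2}\|h\|_2,\qquad\|(Jh)'\|_2=\|h-\lambda Jh\|_2\le2\|h\|_2 .
$$

So $\partial_uK_\lambda g=J_v(\partial_uJ_ug)$ has $L^2_uL^\infty_v$ norm at most $2(2\lambda)^{-1/2}\|g\|_2$, and symmetrically in $v$. Also $\|K_\lambda g\|_\infty\le(2\lambda)^{-1}\|g\|_2$ and $\|\partial_u\partial_vK_\lambda g\|_2\le4\|g\|_2$.

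### The correction

Let $\Phi$ satisfy $(*)$. Cut the circle at a point outside $\omega$, so that $\Omega$ becomes a bounded open subset of the plane. Choose $\chi\in C_c^\infty(\Omega;[0,1])$ with $\chi\,\tau(\Phi)=\tau(\Phi)$. For $z\in X$ put $\Psi=\Phi+\chi z$, with $\chi z$ extended periodically.

Expanding, and using $\mathcal T(\Phi)=\tau(\Phi)$, we get on $\Omega$

$$
\mathcal T(\Psi)=\chi\,\big(z_{uv}+Q(z)\big)+E(z), \tag{5}
$$

where

$$
\begin{aligned}
Q(z)={}&\tau(\Phi)+\Big(\int_0^1\Gamma'(\Phi+s\chi z)z\,ds\Big)(\Phi_u,\Phi_v)\\
&+\Gamma(\Psi)(z_u,\Phi_v)+\Gamma(\Psi)(\Phi_u+\chi z_u,z_v),\\[4pt]
E(z)={}&\chi_uz_v+\chi_vz_u+\chi_{uv}z+\Gamma(\Psi)(\chi_uz,\Psi_v)+\Gamma(\Psi)(\Phi_u+\chi z_u,\chi_vz).
\end{aligned}
$$

Each term of $E(z)$ is a continuous coefficient, supported in $\operatorname{supp}\chi$, times at most one first derivative of an element of $X$. By (X1), $E(z)\in C_tL^2_x$.

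The expression $Q$ is admissible on $\Omega$ and does not depend on $\lambda$. By (4) and Lemma 5, for large $\lambda$ there is $z\in X$ with $z=-K_\lambda Q(z)$ and $\|z\|_\Omega<r$. On $\Omega$ it satisfies

$$
z_{uv}+Q(z)=-2\lambda z_t-\lambda^2z .
$$

Since $\Psi$ takes values in $U$, the map $\phi=\sigma\circ\Psi$ is $\mathcal N$-valued and of class $X$. It equals $\Phi$ outside $\operatorname{supp}\chi$, so it satisfies $(*)$. By Lemma 4 and (5), its control is

$$
f=\tau(\phi)=\sigma'(\Psi)\big[E(z)-\chi(2\lambda z_t+\lambda^2z)\big]\in C_tL^2_x .
$$

Together with the uniqueness in Proposition 2, this proves the first part of Theorem 1. ∎

## 5. The time is sharp

Let $0<T\le L$. Choose an interval $I=(c-T/2,c+T/2)$ disjoint from $\omega$, and distinct points $p,q$ in one component of $\mathcal N$. The constant states $(p,0)$ and $(q,0)$ are homotopic.

Suppose a solution joins them on $[0,T]$. Consider the two characteristic triangles with bases $\{0\}\times\overline I$ and $\{T\}\times\overline I$ and common apex $(T/2,c)$. The force vanishes almost everywhere on both. By Proposition 2(b) and (c), the solution equals $p$ on the first triangle and $q$ on the second. This is impossible at the apex. ∎

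## 6. Proof of Proposition 2

We use Pohlmeyer's identities [Po]. Since $\Pi$ is normal and $\phi_u,\phi_v$ are tangent,

$$
\partial_v|\phi_u|^2=2\,\phi_u\cdot\tau(\phi),\qquad\partial_u|\phi_v|^2=2\,\phi_v\cdot\tau(\phi). \tag{6}
$$

These hold along almost every characteristic line whenever $\phi\in H^1_{\rm loc}$ is $\mathcal N$-valued and $\phi_{uv}\in L^1_{\rm loc}$. Indeed, $\phi_u$ is then absolutely continuous in $v$ for almost every $u$, and symmetrically for $\phi_v$.

If $D\subset\{0\le t\le h\}$ with $h\le1$ and $g\in L^2(D)$, then $K_0g\in X$ solves $z_{uv}=g$ with zero data at $t=0$. On $D$, the integrals defining $K_0g$ and its first derivatives run over a triangle of area at most $h^2/2$ and over segments of length at most $h$. By Cauchy–Schwarz,

$$
\|K_0g\|_D\le3\sqrt h\,\|g\|_{L^2(D)}. \tag{7}
$$

**(a)** Suppose first that $e=\int_{\mathbb R}(|\alpha'|^2+|\beta|^2)\,dx$ is finite. Let $w$ solve $w_{uv}=0$ with data $(\alpha,\beta)$, and let $D=\{0\le t\le h\}$. D'Alembert's formula gives $\|w\|_D\le C(e)$ and $|w(t,x)-\alpha(x)|\le C(e)\sqrt h$ on $D$.

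The expression $F(z)=-\Gamma(w+z)(w_u+z_u,w_v+z_v)$ is admissible on $D$, with $A$ depending only on $e$ and $\mathcal N$. For small $h=h(e)$, estimate (7) and Lemma 5 give $z=K_0F(z)$ such that $w+z$ maps $D$ into $U$. Then $\mathcal T(w+z)=0$ on $D$. By Lemma 4, $\phi=\sigma(w+z)$ is a wave map on $D$, and its data are $(\alpha,P(\alpha)\beta)=(\alpha,\beta)$.

By (6), $|\phi_u|$ depends only on $u$ and $|\phi_v|$ only on $v$. So the energy $\frac12\int(|\phi_u|^2+|\phi_v|^2)\,dx$ still equals $e$ at $t=h$. We may therefore repeat the construction with the same $h$, forwards and backwards in time. The pieces form an element of $X$ because their Cauchy data match.

For general data, replace $(\alpha,\beta)$ by $(\alpha(\pm k),0)$ on $\pm x>k$, and let $\phi^k$ be the resulting wave map. By (b), all $\phi^n$ with $n\ge k$ agree on $\{|t|+|x|\le k\}$. Their limit is the required wave map.

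**(b)** By translation and time reversal, assume that $\Delta\subset\{t\ge0\}$ has its base on $t=0$. Let $\phi,\psi$ be the two maps, and put $w=\phi-\psi$ and $D=\Delta\cap\{t\le h\}$. On $D$, d'Alembert's formula gives $w=K_0(\mathbf 1_Dw_{uv})$, and

$$
w_{uv}=\Gamma(\psi)(\psi_u,\psi_v)-\Gamma(\phi)(\phi_u,\phi_v)+\big(P(\phi)-P(\psi)\big)f .
$$

By (2) and (7), $\|w\|_D\le C\sqrt h\,\|w\|_D$, where $C$ depends only on $\mathcal N$, $\|\phi\|_\Delta$, $\|\psi\|_\Delta$ and $\|f\|_{L^2(\Delta)}$. Hence $w=0$ on $D$ for small $h$. Finitely many steps of the same height exhaust $\Delta$.

**(c)** By (1), $\phi_{uv}\in L^1((0,T)\times\mathbb T)$. So (6) applies and gives $\big|\partial_v|\phi_u|\big|\le|f|$. For almost every $u$, it follows that

$$
\sup_{-u\le v\le T-u}|\phi_u|\le\int_{-u}^{T-u}\big(T^{-1}|\phi_u|+|f|\big)\,dv .
$$

The right side is locally square integrable in $u$, and the same argument applies to $\phi_v$. By (1) and (2), $\phi_{uv}\in L^2((0,T)\times\mathbb T)$. Extend $\phi$ to $t<0$ and $t>T$ by the linear waves with matching Cauchy data. The extension belongs to $X$. ∎
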